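\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\bC}{{\mathbf C}}
\newcommand{\ob}{\mathrm{ob}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Chow}{\operatorname{Chow}}
\newcommand{\Hilb}{\operatorname{Hilb}}
\newcommand{\Cone}{\operatorname{Cone}}
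\newcommand{\spe}{\operatorname{sp}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\ra}{\rightarrow}
\newcommand{\ot}{\otimes}

\title{A Behrend function for stable maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Gromov--Witten invariants of a Calabi--Yau threefold, in every genus, are weighted Euler characteristics of the Chow variety. The weight at a one-cycle depends only on the germ of the threefold along the cycle. We prove that these weights and the Behrend function of stable pairs satisfy the MNOP correspondence at every one-cycle. The same construction applies to sections of holomorphic symplectic fibrations and to elliptic curves in projective holomorphic symplectic varieties, with no GIT presentation of the target.
\end{abstract}

\maketitle

\section{Introduction}

By Behrend's theorem \cite{Be}, a virtual count is a weighted Euler characteristic when the obstruction theory is symmetric. Curve counting has been brought under this theorem in two ways:
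\begin{itemize}
\item Curves in a Calabi--Yau threefold are replaced by sheaves or by stable pairs (\cite{MNOP, PT1}).
\item Twisted maps from a fixed curve to a holomorphic symplectic GIT quotient are compactified by quasimaps (B. Kim \cite{Kim}, and Diaconescu \cite{Dia} for the ADHM quiver).
\end{itemize}

Both constructions avoid stable maps. In either geometry the normal bundle $\mathcal N$ of a smooth curve $\Sigma$ satisfies $\mathcal N^\vee\ot\omega_\Sigma\cong\mathcal N$, so that obstructions are dual to deformations. This duality is lost at multiple covers, contracted components and bubbles. We show that the weighted Euler characteristic formula nevertheless survives for
\begin{itemize}
\item stable maps of any genus to a Calabi--Yau threefold, and stable maps in a section class of a holomorphic symplectic fibration over a curve.
\end{itemize}

The weight lives on the Chow variety in the first case and on a Drinfeld type space of sections in the second (Theorem \ref{main}). For a projective Calabi--Yau threefold $X$ the formula reads
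\[ \deg[\overline M_g(X,\beta)]^{\vir}=\chi(\Chow_\beta(X),\nu_g), \]
where $\nu_g$ is a canonical $\QQ$-valued constructible function whose value at $\gamma$ is an invariant of the germ of $X$ along $\gamma$. Thus every one-cycle, isolated or not, has a Gromov--Witten contribution. There is a similar formula for the reduced count of elliptic curves of fixed complex structure in a projective holomorphic symplectic variety (Theorem \ref{elliptic}). Maps of this kind are the opening example of \cite{Kim}.

The reason is as follows. The holomorphic $3$-form still gives a map from obstructions to cotangent vectors. It is no longer invertible, but it kills the obstruction cone along the strata of the moduli space (Proposition \ref{cone}), and its image contains the differentials of the Chow coordinates (Proposition \ref{chow}). These two facts suffice to produce a Lagrangian cycle (Theorem \ref{index}).

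Local invariants at a one-cycle were defined for stable pairs by Pandharipande and Thomas \cite{PT2} and for one-dimensional sheaves by Maulik and Toda \cite{MT}. The functions $\nu_g$ supply the Gromov--Witten counterpart. Our second main result is that the MNOP correspondence holds \emph{at every one-cycle} of every quasi-projective Calabi--Yau threefold (Theorem \ref{local}). The cycle may be nonreduced and arbitrarily singular. We deduce the correspondence for noncompact threefolds, with no torus action and no compactness of the moduli spaces. The proof uses Pardon's theorem \cite{Pa}, which gives the correspondence for compactly supported enumerative problems in families. We construct one such problem whose answer is $\nu_g(\gamma)$ for stable maps and is a Behrend weighted Euler characteristic for stable pairs.

The Lagrangian method and the idea of a linking number formula for the weight are Behrend's \cite[\S 4]{Be}. Proposition \ref{cone} is modelled on the cone reduction of Kiem and Li \cite{KL} for $2$-forms; for $3$-forms and obstructions see also Clemens \cite{Cl}. Parker \cite{Par} obtained Lagrangian cycles from stable maps to log Calabi--Yau threefolds. His cycles lie in the evaluation space of the boundary, while ours lie in a cotangent bundle over the Chow variety. The regluing and the graph construction of \S \ref{pairs} are Hamiltonian versions of those in \cite{Pa}.

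\section{Weak symmetries}\label{weak}

\subsection{Set-up}
We work over $\CC$. Neighborhoods are taken in the classical topology, and $H_*$ denotes Borel--Moore homology with rational coefficients.

Let $M$ be a quasi-projective DM stack with a perfect obstruction theory of virtual dimension zero and obstruction sheaf $\ob$. Choose a surjection $E\ra\ob$ from a vector bundle. The \emph{obstruction cone} $\bC\subset E$ is the preimage of the curvilinear obstructions. It has pure dimension $\rank E$, and $[M]^{\vir}=0^![\bC]$ (see \cite[\S 2]{Be}).

Let $s$ be a continuous section of $E$ over an open set. Capping $[\bC]$ with the pullback of the Thom class under $c\mapsto c-s$ gives
\[ s^![\bC]\in H_0(s^{-1}\bC). \]
In the same way, a continuous linear map $\rho$ from a bundle of rank $N$ to $E$ gives $\rho^![\bC]\in H_{2N}(\rho^{-1}\bC)$. These classes depend only on the induced maps to the fibers of $\ob$, since two choices are joined by a linear homotopy in the direct sum of the two bundles. They do not change when $s$ or $\rho$ is multiplied by a nonzero constant.

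\begin{Def}
A \emph{weak symmetry} is a finite partition of $M$ into smooth locally closed strata $S$, with algebraic bundle maps $\sigma:E|_S\ra T^*S$ which vanish at every point of $\bC|_S$.
\end{Def}

A weak symmetry restricts to any finer stratification. It factors through the fibers of $\ob$, because $\bC$ contains the kernel of $E\ra\ob$ at each point.

\begin{Def}
Let $U$ be a smooth quasi-projective variety of dimension $N$. A proper morphism $\pi:M_{\red}\ra U$ is \emph{Hamiltonian} if, near each point of $M$, there are holomorphic local coordinates $F_1,\dots,F_N$ of $U$ and continuous sections $\rho_j$ of $E$ such that
\[ \sigma(\rho_j)=d(F_j\circ\pi) \quad\text{on every stratum.} \]
\end{Def}

\subsection{The local index}
Let $Z\subset M$ be compact. A pair $(\psi,s)$ defined near $Z$ is \emph{admissible} if $\psi\ge0$ is a real analytic function with zero set $Z$, and $s$ is a continuous section of $E$ with $\sigma(s)=\partial\psi$ on every stratum.

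\begin{Lemma}\label{radial}
For an admissible pair, $s^{-1}\bC\subset Z$ on a small neighborhood of $Z$. The number
\[ \ind(Z):=\deg s^![\bC]\in\QQ, \]
computed on this neighborhood, does not depend on the pair.
\end{Lemma}

\begin{proof}
Let $(\psi_0,s_0)$ and $(\psi_1,s_1)$ be admissible, and let $(\psi_t,s_t)$, $0\le t\le1$, be the linear interpolation. It suffices to find a neighborhood of $Z$ on which $s_t^{-1}\bC\subset Z$ for all $t$. If $m\in S$ and $s_t(m)\in\bC$, then $\partial(\psi_t|_S)$ vanishes at $m$. So does $d(\psi_t|_S)$, since $\psi_t$ is real.

Suppose that such critical points accumulate at $Z$ from outside $Z$. The curve selection lemma gives a real analytic arc $(m(\lambda),t(\lambda))$ with $m(0)\in Z$ such that, for $\lambda>0$, the point $m(\lambda)\in S\setminus Z$ is critical for $\psi_{t(\lambda)}|_S$. The two analytic functions $\psi_i(m(\lambda))$ vanish at $\lambda=0$ and are positive afterwards. Hence both have positive derivative for small $\lambda>0$. This is a contradiction.
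\end{proof}

The proof works equally for a locally finite analytic stratification of a neighborhood of $Z$.

\subsection{The Lagrangian cycle}
To a conic Lagrangian cycle $\Lambda=\sum m_Y[T^*_YU]$, where the $Y\subset U$ are closed subvarieties, we associate the constructible function
\begin{equation}\label{CC} \nu=\sum(-1)^{\dim Y}m_Y\,\mathrm{Eu}_Y . \end{equation}
We use Kashiwara's index theorem in the following form. Let $Z\subset U$ be a compact algebraic subset, and let $\psi\ge0$ be real analytic near $Z$ with zero set $Z$. Then the intersection number of $\Lambda$ with the graph of $\partial\psi$, over a small neighborhood of $Z$, is $\chi(Z,\nu)$. This is \cite[Theorem 9.5.3]{KS} on the open set $\{\psi<\epsilon\}$. Such a $\psi$ always exists: take the sum of the squared Fubini--Study norms of equations of $Z$.

\begin{Thm}\label{index}
Let $\pi$ be Hamiltonian. Then $\nu(b):=\ind(\pi^{-1}(b))$ is a constructible function on $U$, and
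\[ \ind(\pi^{-1}Z)=\chi(Z,\nu) \]
for every compact algebraic subset $Z\subset U$. If $\pi^{-1}Z$ is open in $M$, the left side is $\deg[\pi^{-1}Z]^{\vir}$.
\end{Thm}

\begin{proof}
Locally, $dF_j\mapsto\rho_j$ is a continuous linear map
\[ \rho:\pi^*T^*U\ra E \quad\text{with}\quad \sigma\circ\rho=d(\pi|_S)^* \text{ on every } S. \]
This condition on $\rho$ is convex. By averaging over stabilizers and using a partition of unity, we obtain a global $\rho$.

Refine the strata so that $\pi$ maps each $S$ submersively onto a smooth locally closed subvariety of $U$. Put
\begin{equation}\label{I} I=\bigcup_S\overline{T^*_{\pi(S)}U}. \end{equation}
If $m\in S$ and $\rho(m,v)\in\bC$, then $d(\pi|_S)^*v=0$. Hence the proper map $\pi^*T^*U\ra T^*U$ sends $\rho^{-1}\bC$ into $I$. Since $I$ is algebraic of pure dimension $N$, the class
\[ \Lambda(M):=\pi_*\rho^![\bC]\in H_{2N}(I) \]
is an algebraic conic Lagrangian cycle. By convexity it is independent of $\rho$, and over any open subset of $U$ it can be computed with a $\rho$ defined only there.

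For $Z$ and $\psi$ as above, the pair $(\psi\circ\pi,\rho(\partial\psi))$ is admissible for $\pi^{-1}Z$. By the projection formula,
\begin{equation}\label{graph} \ind(\pi^{-1}Z)=\Lambda(M)\cdot\mathrm{graph}(\partial\psi). \end{equation}
The right side is the integral over $Z$ of the function \eqref{CC} associated to $\Lambda(M)$. Taking $Z$ to be a point shows that this function is $\nu$. Finally, if $\pi^{-1}Z$ is open, the pair $(0,0)$ is admissible.
\end{proof}

\begin{Prop}\label{symmetric}
Let $M$ be a scheme with a symmetric obstruction theory, and let $\nu_M$ be its Behrend function. Restriction of $\ob=\Omega_M$ to suitable strata is a weak symmetry, every proper $\pi$ is Hamiltonian, and $\ind(Z)=\chi(Z,\nu_M)$ for every compact algebraic subset $Z\subset M$.
\end{Prop}

\begin{proof}
Take a closed embedding of $M$ in a smooth variety $U_0$, and let $E=T^*U_0|_M$. By \cite[\S 4]{Be}, $[\bC]$ is the conic Lagrangian cycle associated to $\nu_M$. It is therefore contained in the conormal bundles of a Whitney stratification, which is the first claim. For the second, lift $F_j\circ\pi$ locally to $U_0$ and let $\rho_j$ be its differential. For the third, apply Theorem \ref{index} to the embedding, with $\rho=\mathrm{id}$.
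\end{proof}

\section{Stable Maps}

\subsection{Set-up}
Let $X$ be a smooth quasi-projective variety with an algebraic $3$-form $\Omega$. We consider two cases.
\begin{itemize}
\item[(T)] $X$ is a \emph{Calabi--Yau threefold}, that is, $\dim X=3$ and $\Omega$ vanishes nowhere. Let $M=\overline M_g(X,\beta)$ with $\beta\neq0$.
\item[(F)] $p:X\ra C$ is a \emph{holomorphic symplectic fibration} over a smooth projective curve. This means that $p$ is smooth, that $X$ is projective over a scheme affine over $C$, and that $\Omega$ is a nondegenerate section of $p^*\omega_C\ot\Omega^2_{X/C}\subset\Omega^3_X$. Let $M=\overline M_{g(C)}(X,\beta)$ with $p_*\beta=[C]$.
\end{itemize}
Case (F) includes the twisted quotients $(\mathbf M\ot W)^s/G$ of \cite[\S 4]{Kim} when $W^s=W^{ss}$ and $G$ acts freely on it. It also includes $C\times Y$ for $C$ elliptic and $Y$ projective and holomorphic symplectic. The virtual dimension is zero in both cases. In (F) this follows from $T_{X/C}\cong\Omega_{X/C}\ot p^*\omega_C$.

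Fix a projective compactification $\overline X$ (over $C$ in case (F)) and a very ample line bundle $L$ on it. In case (T), let $B=\Chow_\beta(X)$ and let $\pi(f)$ be the cycle of $f$. In case (F), a stable map $f$ consists of a section $f_C$ and rational trees in fibers. Let $D_f$ be the divisor on $C$ which records the $L$-degrees of these trees, and put $\pi(f)=(f_C,D_f)$. The set $B$ of pairs so obtained is given a variety structure in \S \ref{chowforms}.

\begin{Thm}\label{main}
In both cases, $\nu(b):=\ind(\pi^{-1}(b))$ is a constructible function $B\ra\QQ$ with the following properties.
\begin{enumerate}
\item For every compact open subset $B'\subset B$,
\[ \deg[\pi^{-1}B']^{\vir}=\chi(B',\nu). \]
\item The value $\nu(b)$ depends only on the set of maps $\pi^{-1}(b)$ and on the analytic germ of $(X,\Omega)$ along the union of their images. In case (T), it depends only on $g$, the cycle $b$, and the germ along its support.
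\item If $f$ is the embedding of a smooth curve in case (T), or a section in case (F), then $\nu(\pi(f))$ is the value of the Behrend function of $M$ at $f$.
\end{enumerate}
\end{Thm}

\begin{proof}
A weak symmetry is constructed in \S \ref{threeform}, and $\pi$ is shown to be Hamiltonian in \S \ref{chowforms}. Constructibility and (1) then follow from Theorem \ref{index}.

For (2): The analytic germ of $M$ along $\pi^{-1}(b)$, its obstruction theory, and the map $\sigma$ of \eqref{sigma} are constructed from the germ of $(X,\Omega)$. Given two algebraic realizations of this germ, apply Lemma \ref{radial} on a common refinement of the two stratifications.

For (3): The fiber of $\pi$ through $f$ is the point $f$. Near $f$ the stack $M$ is a scheme whose obstruction theory is given by the cohomology of the normal bundle. It is symmetric by Serre duality, as in \cite[Proposition 3.5]{Kim}, and \eqref{sigma} is the resulting identification $\ob\cong\Omega_M$ up to sign. Now use Proposition \ref{symmetric}.
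\end{proof}

\subsection{The $3$-form}\label{threeform}
Choose $E$ so that it surjects onto the obstruction sheaf relative to the stack of nodal curves. The fiber of this sheaf at $f:\Sigma\ra X$ is $H^1(\Sigma,f^*T_X)$.

Stratify $M$ so that the number of nodes is constant on each stratum $S$. A tangent vector $\delta\in T_fS$ then lifts, locally on $\Sigma$, to the universal curve, and we may differentiate $f$ along the lift. A change of lift changes $\delta f$ by a vector tangent to the curve. Hence
\[ y_\delta:=\Omega(\,\cdot\,,\delta f,df)\in H^0(\Sigma,f^*\Omega_X\ot\omega_\Sigma) \]
is well defined. Using Serre duality, put
\begin{equation}\label{sigma} \sigma(c)(\delta)=\langle c,y_\delta\rangle,\qquad c\in H^1(\Sigma,f^*T_X). \end{equation}

\begin{Prop}\label{cone}
After refining the strata, $\sigma$ is a weak symmetry.
\end{Prop}

\begin{proof}
By Noetherian induction, it suffices to show that $\sigma$ vanishes on each irreducible component of $\bC|_S$ which dominates an irreducible stratum $S$. Let $(f,c)$ be the generic point of such a component, over an algebraically closed field $K\supset\CC$. Every vector field on $S$ extends to a derivation $\delta$ of $K$. We must show that $\langle c,y_\delta\rangle=0$.

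The point $c$ is a curvilinear obstruction \cite[Proposition 4.7]{BF}. That is, there are an integer $n\ge1$, a nodal curve $\Sigma'$ over $K'=K[\epsilon]/(\epsilon^{n+1})$ extending $\Sigma$, and an extension of $f$ modulo $\epsilon^n$ whose obstruction to extending to $\Sigma'$ is $c$. Choose smooth points $x_i\in\Sigma$ with affine complement. The map extends to $f'$ on the complement and to $f_i''$ near $x_i$. The differences
\[ f'-f_i''=\epsilon^nV_i \]
give polar parts $V_i$ which represent $c$ up to sign.

Let $\vartheta=\epsilon\,\partial/\partial\epsilon$, and extend $\delta$ to $K'$ by $\delta\epsilon=0$. Both derivations of $K'$ lift \'etale locally to $\Sigma'$. Indeed, a node has an equation $xy=\epsilon^k$ with $1\le k\le n+1$, and there we may take $\vartheta+kx\,\partial/\partial x$ and $\delta$. Consider the relative $1$-form
\[ \eta=\Omega(\vartheta f',\delta f',df'). \]
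On the smooth locus it is independent of the lifts, because $\Omega$ is alternating. The lifts just given show that it is regular at the nodes. So $\eta$ is a section of $\omega_{\Sigma'/K'}$ away from the $x_i$.

Near $x_i$, choose lifts which kill a local coordinate. Then $\vartheta f_i''$ is divisible by $\epsilon$, and $\vartheta f'=\vartheta f_i''+n\epsilon^nV_i$. Since $\epsilon^{n+1}=0$,
\[ \eta=\Omega(\vartheta f_i'',\delta f_i'',df_i'')+n\epsilon^n\,\Omega(V_i,\delta f,df). \]
The first term is regular at $x_i$. By the residue theorem,
\[ 0=\sum_i\mathrm{Res}_{x_i}\eta=\pm n\epsilon^n\langle c,y_\delta\rangle . \qedhere \]
\end{proof}

\subsection{Contour integrals}
Let $\Gamma$ be a finite union of disjoint oriented circles in the smooth locus of the domain of $f_0\in M$. Suppose that a holomorphic $1$-form $\alpha$ and a holomorphic vector field $V$, defined near $f_0(\Gamma)$, satisfy
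\[ d\alpha=\iota_V\Omega . \]
The contour persists for $f$ near $f_0$. The section $f^*V$ on a collar of $\Gamma$ defines a \v Cech class $\rho(f)\in H^1(\Sigma,f^*T_X)$, holomorphic in $f$. We fix its sign by $\langle\rho,y\rangle=\frac1{2\pi i}\oint_\Gamma y(V)$.

\begin{Lemma}\label{contour}
If $F(f)=\frac1{2\pi i}\oint_\Gamma f^*\alpha$, then $\sigma(\rho)=dF$ on every stratum.
\end{Lemma}

\begin{proof}
By Cartan's formula,
\[ \delta\oint_\Gamma f^*\alpha=\oint_\Gamma d\alpha(\delta f,df)=\oint_\Gamma\Omega(V,\delta f,df)=\oint_\Gamma y_\delta(V). \qedhere \]
\end{proof}

\subsection{Chow forms}\label{chowforms}
In case (T), let $a$ range over $H^0(\overline X,L)$. In case (F), let $a$ range over the sections of a very ample line bundle on $C$, pulled back to $\overline X$. In both cases let $b$ range over $H^0(\overline X,L)$. The resultant $R_f(a,b)$ of $f^*a$ and $f^*b$ is a nonzero bihomogeneous polynomial, defined up to a scalar. For general sections it satisfies
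\begin{equation}\label{resultant}
\frac{R_f(a,b)}{R_f(a,b')}=\prod_{x\in\dv f^*a}\frac b{b'}(f(x)),\qquad
\frac{R_f(a,b)}{R_f(a',b)}=\prod_{x\in\dv f^*b}\frac a{a'}(f(x)).
\end{equation}
It is defined in families (see \cite{KM}). So it gives a morphism from $M_{\red}$ to the projective space $\PP^N$ of polynomials of this bidegree.

In case (T), $R_f$ is the Chow form of the cycle of $f$. In case (F),
\[ R_f(a,b)=R_{f_C}(a,b)\prod_{x\in D_f}a(x). \]
For general $a$, the linear factors of $R_f(a,\cdot)$ are the evaluations at the points $f_C(x)$ with $a(x)=0$. Thus $R_f$ and $(f_C,D_f)$ determine each other. In both cases we identify $\pi(f)$ with $R_f$.

\begin{Prop}\label{chow}
There is a Zariski open subset $U\subset\PP^N$ such that $\pi:M_{\red}\ra U$ is Hamiltonian.
\end{Prop}

\begin{proof}
We first arrange properness. In case (T), remove from $\PP^N$ the Chow forms of the cycles of $\overline X$ which meet $\overline X\setminus X$.

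In case (F), let $\overline M$ be the closure of $M$ among the stable maps to $\overline X$, and remove $\pi(\overline M\setminus M)$. To see that $\pi(M)\subset U$, we check that a limit of maps $f_k\in M$ belongs to $M$ if its section component lies in $X$. By hypothesis, $X$ maps properly over $C$ to the total space of a vector bundle. The $f_k$ induce sections of this bundle. These converge at general points of $C$, hence converge. So the images of the $f_k$ stay in a compact subset of $X$.

Now fix $f_0\in M$ and choose general pairs $(a_j,b_j)$, $0\le j\le N$. The evaluations $R\mapsto R(a_j,b_j)$ are homogeneous coordinates on $\PP^N$, and none vanishes at $\pi(f_0)$. Therefore the functions
\begin{equation}\label{Fj} F_j=\log\frac{R(a_j,b_j)}{R(a_{j-1},b_{j-1})},\qquad 1\le j\le N, \end{equation}
are local coordinates. By \eqref{resultant}, up to a constant,
\begin{equation}\label{slices}
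F_j(f)=\sum_{x\in\dv f^*a_j}\log\frac{b_j}{b_{j-1}}(f(x))+\sum_{x\in\dv f^*b_{j-1}}\log\frac{a_j}{a_{j-1}}(f(x)).
\end{equation}
For $f$ near $f_0$, these divisors consist of simple smooth points. Each summand has the form $\frac1{2\pi i}\oint f^*(H\,dw/w)$ over a small circle around $x$. Here $H$ is the logarithm in the summand, and $w$ is a local equation of $a_j=0$ or $b_{j-1}=0$.

By Lemma \ref{contour}, it remains to solve
\begin{equation}\label{V} \iota_V\Omega=dH\wedge dw/w. \end{equation}
In case (T), contraction with $\Omega$ is an isomorphism $T_X\ra\Omega^2_X$. In case (F), it maps $T_{X/C}$ isomorphically onto $p^*\omega_C\wedge\Omega_X$, and one of $H$, $w$ is pulled back from $C$. So $V$ exists in both cases.
\end{proof}

\section{The Elliptic Curve Example}

Let $(Y,\omega)$ be a smooth projective holomorphic symplectic variety and let $C$ be an elliptic curve with a translation invariant form $dt\ne0$. Then $X=C\times Y$ with $\Omega=dt\wedge\omega$ is in case (F). Take the class $([C],\beta)$, where $\beta\neq0$ is an effective curve class of $Y$. Its virtual count is zero, so one uses the reduced class.

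Let $L_Y$ be very ample on $Y$, let $\ell=L_Y\cdot\beta$, and let $L$ be the product of $L_Y$ with a very ample bundle on $C$. The norm of $f^*L_Y$ defines a morphism
\[ e:M\ra\mathrm{Pic}^\ell(C),\qquad e(f)=f_C^*L_Y\ot\cO_C(D_f). \]
Let $M_0$ be a fiber of $e$, and let $B_0=\pi(M_0)$. Translation gives an \'etale covering $M_0\times C\ra M$ of degree $\ell^2$.

The cosection $\varsigma(c)=\langle c,\omega(\cdot,df)\rangle$ vanishes on $\bC$ by \cite{KL}. It is surjective (see the proof below). With $E'=\ker(\varsigma:E\ra\cO_M)$, the reduced class is $[M]^{\red}=0^!_{E'}[\bC]$. The virtual number of maps $C\ra Y$ up to translation is
\[ N_{C,\beta}=\ell^{-2}\deg\big(e^*[\mathrm{pt}]\cap[M]^{\red}\big). \]

\begin{Thm}\label{elliptic}
The local indices of $\bC|_{M_0}\subset E'|_{M_0}$ along the fibers of $\pi$ define a constructible function $\nu^{\red}$ on $B_0$, and
\[ N_{C,\beta}=\ell^{-2}\,\chi(B_0,\nu^{\red}). \]
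\end{Thm}

\begin{proof}
By translation invariance, $\bC|_{M_0}$ has pure dimension $\rank E'$. Its intersection with the zero section of $E'$ has degree $\ell^2N_{C,\beta}$. The proofs of Lemma \ref{radial} and Theorem \ref{index} use only a bundle and a cycle of dimension equal to its rank which is killed by $\sigma$. Refine the strata so that $M_0$ is a union of strata. It then suffices to choose the sections $\rho_j$ inside $E'$.

Let $b$ be a general section of $L_Y$. A local coordinate of $e(f)$ is $\sum_{x\in\dv f^*b}t(f(x))$. Apply Lemma \ref{contour} with $\alpha=t\,dw/w$ around each of these $\ell$ points, where $w$ is a local equation of $b=0$ on $Y$. The vector field is given by $\iota_V\omega=-dw/w$. We obtain a local section $\rho_0$ with $\varsigma(\rho_0)=-\ell$, such that $\sigma(\rho_0)$ vanishes on the strata of $M_0$. Replace $\rho_j$ by $\rho_j+\ell^{-1}\varsigma(\rho_j)\rho_0$.
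\end{proof}

\section{Stable Pairs}\label{pairs}

\subsection{The local correspondence}
\emph{From now on $X$ is a quasi-projective Calabi--Yau threefold.} Write $\nu_g$ for the function of Theorem \ref{main}. Let $\overline M{}'_g(X,\beta)$ be the stack of stable maps with possibly disconnected domain of arithmetic genus $g$ and with no contracted connected component. Propositions \ref{cone} and \ref{chow} apply to it without change and give functions $\nu'_g$.

Let $P_n(X,\beta)$ be the moduli scheme of stable pairs, with its symmetric obstruction theory \cite{PT1, HT} and its Behrend function $\nu_P$. Its cycle map to $U$ is proper. Let $P_n(X,\gamma)$ be the fiber over $\gamma\in\Chow_\beta(X)$. Define
\[ Z^{GW}_\gamma(u)=\sum_g\nu'_g(\gamma)\,u^{2g-2},\qquad
Z^{PT}_\gamma(q)=\sum_n\chi(P_n(X,\gamma),\nu_P)\,q^n . \]

The stack $\overline M{}'_g$ is a disjoint union of quotients of products of connected moduli stacks by symmetric groups. On a product, the sum of admissible pairs is admissible, so the index is multiplicative. Hence
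\begin{equation}\label{exp}
1+\sum_\gamma Z^{GW}_\gamma(u)\,\mathbf t^\gamma=\exp\Big(\sum_{g,\gamma}\nu_g(\gamma)\,u^{2g-2}\,\mathbf t^\gamma\Big)
\end{equation}
in the completed monoid algebra of effective one-cycles.

\begin{Thm}\label{local}
\begin{enumerate}
\item For every $\gamma\in\Chow_\beta(X)$, the series $Z^{PT}_\gamma(q)$ is the expansion of a rational function, and
\[ Z^{GW}_\gamma(u)=Z^{PT}_\gamma(q)\quad\text{under}\quad -q=e^{iu}. \]
\item There is a finite algebraic stratification of $\Chow_\beta(X)$ on whose strata the whole series $Z^{GW}_\gamma$ is constant.
\item For every constructible subset $B'\subset\Chow_\beta(X)$, the series
\[ \sum_g\chi(B',\nu'_g)\,u^{2g-2}\quad\text{and}\quad\sum_n\chi(\pi^{-1}B',\nu_P)\,q^n \]
satisfy the same correspondence.
\end{enumerate}
\end{Thm}

\begin{proof}
Parts (1) and (2) are proven in \S \ref{finish}. By them, the two series in (3) are the same finite linear combination of the series in (1).
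\end{proof}

\subsection{Some results from \cite{Pa}}
Let $\Xi\subset\CC^N$ be a ball around $0$. Let $\xi:\cX\ra\Xi$ be a submersion of complex manifolds, not necessarily proper, whose fibers are threefolds with trivial canonical bundle. Let $\cZ$ be the analytic space of compact one-cycles in the fibers. Each of the spaces
\[ \cM=\overline M{}'_g(\cX/\Xi)\quad\text{or}\quad\cM=P_n(\cX/\Xi) \]
has a proper cycle map $\pi:\cM\ra\cZ$, a perfect obstruction theory relative to $\Xi$, and a class $[\cM]^{\vir}\in H_{2N}(\cM)$. We use these constructions in the complex analytic category, as is done in \cite{Pa} (see Remark 1.8 there).

\begin{Thm}\label{pardon} {\em (\cite[Theorem 1.7]{Pa})}
For $\theta\in H^{2N}_c(\cZ,\ZZ)$, the series $\sum_nq^n\int_{[P_n(\cX/\Xi)]^{\vir}}\pi^*\theta$ is the expansion of a rational function. Under $-q=e^{iu}$ it equals $\sum_gu^{2g-2}\int_{[\overline M{}'_g(\cX/\Xi)]^{\vir}}\pi^*\theta$.
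\end{Thm}

Since $\Xi$ is a manifold, $H^{2N}_c(\cZ)$ is the group denoted by $H^0_c(\cZ/\Xi)$ in \cite{Pa}.

\subsection{Regluing}
Fix $\gamma$, with support $|\gamma|$. Choose the general pairs $(a_j,b_j)$ of \eqref{Fj} so that the corresponding hyperplanes meet $|\gamma|$ transversally, at smooth and pairwise distinct points. Normalize $F_j(\gamma)=0$.

Each point $x$ of $|\gamma|$ on $a_j=0$ or on $b_{j-1}=0$ comes with the index $j(x)=j$ and with functions $H$, $w$ as in \eqref{slices}. Around these points take disjoint polydiscs $\Delta\times\DD$, $\dim\DD=2$, with coordinates $(w,z_1,z_2)$ such that
\[ |\gamma|\cap(\Delta\times\DD)=\Delta\times\{0\},\qquad \Omega=dw\wedge dz_1\wedge dz_2 . \]
For a cycle $\gamma'$ near $\gamma$, let $F_x^w(\gamma')$ be the sum of $H$ over the zero-cycle $\gamma'\cdot(\{w\}\times\DD)$. It is holomorphic in $w$, and $F_j=\sum_{j(x)=j}F_x^0$ up to a constant. The solution $V_x$ of \eqref{V} is tangent to the slices $\{w\}\times\DD$. On each slice with $w\ne0$ it is the Hamiltonian vector field of $H/w$.

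Cut a thin neighborhood of $|\gamma|$ along a hypersurface $|w|=\mathrm{const}$ in each polydisc. Reglue it along a collar by the time $\xi_{j(x)}$ flow of $V_x$. After shrinking around $|\gamma|$, we obtain a family $\cX\ra\Xi$ whose central fiber is a neighborhood of $|\gamma|$ in $X$. The flows preserve $\Omega$ because $\iota_{V_x}\Omega$ is closed. So all fibers have trivial canonical bundle. We replace $\cZ$ by a small neighborhood of $\gamma$.

Let $M$ be the central fiber of one of the spaces $\cM$. It is an open subset of the corresponding moduli space of $X$. The obstruction to following the family to first order is a map
\[ \kappa=(\kappa_1,\dots,\kappa_N):\CC^N\ot\cO_M\ra\ob . \]

\begin{Lemma}\label{KSclass}
There is a constant $c_0\neq0$ such that $\sigma(\kappa_j)=c_0\,dF_j$ for all $j$.
\end{Lemma}

\begin{proof}
The Kodaira--Spencer class in the direction $\xi_j$ is the sum of the \v Cech classes of the $V_x$ with $j(x)=j$. We compute the contribution of one $x$.

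For a stable map $f$, the obstruction is the pullback of this class. Choose a circle $|w|=r$ in the collar which avoids the images of the nodes and of the critical points of $w\circ f$. Apply Lemma \ref{contour} to its preimage, with $\alpha=H\,dw/w$. The resulting function is $\frac1{2\pi i}\oint F_x^w\,dw/w=F_x^0$.

For a stable pair $\mathbb I$, shrink the collar to $\Delta'\times\DD$, where $\Delta'$ is an annulus over which the cokernel of the pair vanishes. There the pair is a Cohen--Macaulay curve which is finite, hence flat, over $\Delta'$. It is therefore a map $h:\Delta'\ra\Hilb^m(\DD)$. The complex $\mathcal T=R\mathcal Hom(\mathbb I,\mathbb I)_0[1]$ has compact support, and its direct image from the collar to $\Delta'$ is the bundle $h^*T_{\Hilb}$.

The obstruction is the product of the Atiyah class and the Kodaira--Spencer class \cite{HT}. Contracting the Atiyah class with $V_x$ gives the deformation of $\mathbb I$ by the flow of $V_x$. Hence, up to a universal sign, the obstruction is the image of the induced vector field $V_x^{[m]}$ under the Mayer--Vietoris map
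\[ H^0(\Delta',h^*T_{\Hilb})\ra H^1(X,\mathcal T)=\ob|_{\mathbb I}. \]
Let $\delta\in H^0(X,\mathcal T)$ be tangent to a stratum. Compute the Serre pairing by integrating first along $\DD$. Up to a universal nonzero factor, the result is
\[ \oint\omega_{\Hilb}(V_x^{[m]},\delta h)\,dw, \]
where $\omega_{\Hilb}$ is the form given by Serre duality on $\DD$. On the dense locus of $m$ distinct points, $\omega_{\Hilb}$ is a universal nonzero multiple of the sum of $m$ copies of $dz_1\wedge dz_2$. So, up to this factor, $V_x^{[m]}$ is the Hamiltonian vector field of $F_x^w/w$ on all of $\Hilb^m(\DD)$. The pairing is thus a universal nonzero multiple of
\[ \frac1{2\pi i}\oint\delta(F_x^w)\,\frac{dw}w=\delta(F_x^0). \qedhere \]
\end{proof}

\subsection{Specialization}
For an analytic space or stack $\xi:\mathcal Y\ra\Xi$ with central fiber $\mathcal Y_0$, let
\[ \Cone(\mathcal Y)\subset\mathcal Y_0\times\CC^N \]
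be the set of limits of $(y,\xi(y)/r)$ as $r\ra0$. It is the support of the normal cone of $\mathcal Y_0$. There is a specialization map $\spe:H_*(\mathcal Y)\ra H_*(\Cone(\mathcal Y))$, which commutes with proper pushforward.

\begin{Lemma}\label{special}
We have $\Cone(\cM)\subset\kappa^{-1}\bC$, and
\[ \spe[\cM]^{\vir}=\kappa^![\bC]\quad\text{in } H_{2N}(\kappa^{-1}\bC). \]
\end{Lemma}

\begin{proof}
Locally, $\cM$ with its obstruction theory is the zero locus of a map $\phi:Q\times\Xi\ra\CC^k$, where $Q$ is smooth of dimension $k$. In this model $\bC$ is the limit of the graphs of $\phi(\cdot,0)/r$ as $r\ra0$, and $\kappa=\partial\phi/\partial\xi$. Let $W$ be the closure of
\[ \{(a,v,c,r,\tau):\ \phi(a,rv)=r\tau c,\ r\tau\neq0\}\subset Q\times\CC^N\times\CC^k\times\CC^2 . \]
Since $\phi(a,rv)=\phi(a,0)+r\,\frac{\partial\phi}{\partial\xi}(a,0)v+O(r^2)$, every point of $W$ with $r=0$ satisfies
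\begin{equation}\label{support} a\in M,\qquad \tau c-\kappa v\in\bC . \end{equation}
The points with $c=0$ give the first assertion.

Setting $\tau=1$ and letting $r\ra0$ gives the cycle
\[ \bC'=\{(v,c):c-\kappa v\in\bC\}. \]
Letting first $\tau\ra0$ and then $r\ra0$ gives a cycle $\bC''$, the specialization of the obstruction cone of $\cM$. Both are globally defined cycles in $\CC^N\times E$.

The space $W$ is the local model of the double deformation space used in \cite{KKP}, and we compare $\bC'$ and $\bC''$ as is done there. Let $W_0$ be the part of the divisor of $r$ which is not contained in $\tau=0$. Its restriction to $0\le\tau\le1$ is a homology from $\bC'$ to its fiber at $\tau=0$. That fiber differs from $\bC''$ by the canonical rational equivalence which commutes the divisors $r=0$ and $\tau=0$. This equivalence is supported in $r=\tau=0$ and is compatible with smooth pullback \cite{Kr}. So both steps are independent of the local model. They give a global homology between $\bC'$ and $\bC''$ inside the set \eqref{support} with $0\le\tau\le1$.

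Intersect this homology with $c=0$ and forget $\tau$. By \eqref{support} the result lies in $\kappa^{-1}\bC$. Finally, $0^![\bC']=(-\kappa)^![\bC]=\kappa^![\bC]$, while $0^![\bC'']=\spe[\cM]^{\vir}$ because Gysin maps commute with specialization.
\end{proof}

\subsection{One Lagrangian for all moduli spaces}\label{finish}
Near $\gamma$, trivialize $T^*U$ by the $dF_j$, so that $\Cone(\cZ)\subset T^*U$. Let $I_g\subset T^*U$ be the algebraic conic Lagrangian \eqref{I} for $\overline M{}'_g(X,\beta)$.

\begin{Prop}\label{common}
\begin{enumerate}
\item There is a number $g_0$, depending only on $(\overline X,L)$ and $L\cdot\beta$, such that $\Cone(\cZ)\subset\bigcup_{|g|\le g_0}I_g$ near $\gamma$.
\item For every $\cM$, we have $\Lambda(M)=\spe\,\pi_*[\cM]^{\vir}$ near $\gamma$. In particular, $\Lambda(M)$ is supported there on $\Cone(\cZ)$.
\end{enumerate}
\end{Prop}

\begin{proof}
By Lemma \ref{KSclass}, we may use $\rho=c_0^{-1}\kappa$ in the proof of Theorem \ref{index}.

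For (1): For a cycle $z=\sum m_iC_i$, let $g(z)$ be the arithmetic genus of the disjoint union of $m_i$ copies of the normalization of each $C_i$. Let $n(z)=\chi(\cO_{|z|})$. Both numbers are constant on a dense open subset of each of the finitely many irreducible components of $\cZ$ through $\gamma$.

Let $z$ tend to $\gamma$ in such a subset. By properness, a subsequence of the pairs $\cO\ra\cO_{|z|}$ converges to a stable pair on $X$ of degree at most $L\cdot\beta$. The Euler characteristics of such pairs are bounded below. Hence so is $n(z)$, and so is $\sum(1-g_i)\ge n(z)$, where $g_i$ is the geometric genus of $C_i$. Also $\sum m_i\le L\cdot\beta$, since each $C_i$ subconverges to a nonzero cycle. Thus
\[ g(z)=1+\sum m_i(g_i-1) \]
is bounded in absolute value by a number $g_0$ as stated.

The closed images of the spaces $\overline M{}'_g(\cX/\Xi)$ with $|g|\le g_0$ therefore cover a neighborhood of $\gamma$ in $\cZ$. By properness, a point of $\Cone(\cZ)$ lifts to $\Cone(\cM)$ for one of them. By Lemma \ref{special}, the lift lies in $\rho^{-1}\bC$, which maps into $I_g$.

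For (2): Push the identity of Lemma \ref{special} forward to $T^*U$. It holds in $H_{2N}(I\cup\Cone(\cZ))$, where $I$ is the set \eqref{I} for $M$. This union has dimension at most $N$ by (1), so the identity is one of cycles.
\end{proof}

\begin{proof}[Proof of Theorem \ref{local} (1) and (2)]
Let $\psi=\sum|F_j|^2$. In our trivialization, $\partial\psi=(\overline F_1,\dots,\overline F_N)$. Extend this map continuously from the central fiber to $v:\cZ\ra\CC^N$. By Proposition \ref{common} (1) and the curve selection argument of Lemma \ref{radial}, there is a compact neighborhood $\cK$ of $\gamma$ in $\cZ$ over which the graph of $v$ meets $\Cone(\cZ)$ only above $\gamma$.

For some $r_0>0$ and all $0<r\le r_0$, the map $\xi-rv$ has no zero on the boundary of $\cK$. Indeed, a limit of such zeros as $r\ra0$ would give a point $(z,v(z))\in\Cone(\cZ)$ with $z\neq\gamma$. Let
\[ \theta\in H_c^{2N}(\cZ,\ZZ) \]
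be the pullback of the orientation class in $H^{2N}(\CC^N,\CC^N\setminus0)$ under $\xi-r_0v$ on the interior of $\cK$. The class $\theta$ does not depend on a choice of moduli space. Letting $r$ go from $r_0$ to $0$, and using Proposition \ref{common} (2) and \eqref{graph}, we find for every $\cM$
\begin{align*}
\int_{[\cM]^{\vir}}\pi^*\theta&=(\spe\,\pi_*[\cM]^{\vir})\cdot\mathrm{graph}(v)\\
&=\Lambda(M)\cdot\mathrm{graph}(\partial\psi)=\ind(\pi^{-1}(\gamma)).
\end{align*}
For stable maps the last number is $\nu'_g(\gamma)$ by definition. For stable pairs it is $\chi(P_n(X,\gamma),\nu_P)$ by Proposition \ref{symmetric}. Now (1) follows from Theorem \ref{pardon}.

Apply Proposition \ref{common} at every $\gamma$. It shows that the cycles $\Lambda(\overline M{}'_g(X,\beta))$, for all $g$, are supported on the single algebraic conic Lagrangian $\bigcup_{|g|\le g_0}I_g$. By \eqref{CC}, all the $\nu'_g$ are linear combinations of a fixed finite set of Euler obstructions. This proves (2).
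\end{proof}

\subsection{Consequences}
The correspondence imposes conditions on the Behrend function of stable pairs at every cycle.

\begin{Cor}
Let $g_\gamma$ be the sum of the geometric genera of the irreducible components of $|\gamma|$. The coefficient of $\mathbf t^\gamma$ in
$\log(1+\sum_{\gamma'}Z^{PT}_{\gamma'}\mathbf t^{\gamma'})$
is a rational function of order at least $2g_\gamma-2$ at $q=-1$.
\end{Cor}

\begin{proof}
By Theorem \ref{local} and \eqref{exp}, this coefficient is $\sum_g\nu_g(\gamma)u^{2g-2}$. There is no connected stable map of genus less than $g_\gamma$ with cycle $\gamma$.
\end{proof}

\begin{Rmk}
For the ADHM quiver with one-dimensional framing, the twisted quasimap spaces of \cite{Kim} are moduli spaces of stable pairs on a local curve \cite{Dia}. Theorem \ref{local} therefore computes their Behrend weighted Euler characteristics by stable maps, over each point of the Chow variety. For a general Nakajima quiver variety, one can ask to compare the Behrend function of the twisted quasimap space with the function $\nu$ of case (F). We do not prove such a comparison here.
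\end{Rmk}

\end{document}
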